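# Local minima of the Yang–Mills energy on four-manifolds

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

This paper is concerned with the converse of a familiar fact. On a closed oriented Riemannian 4-manifold an instanton, that is, a self-dual or anti-self-dual connection, minimises the Yang–Mills energy. The problem is whether every *local* minimum comes from instantons. Allowance must be made for abelian connections with harmonic curvature, and for sums of a self-dual and an anti-self-dual connection with commuting holonomy groups. All these cases are covered by one condition, that $F^+$ and $F^-$ commute after arbitrary parallel transport. A connection satisfying it will be called *split*. For $SU(2)$ this means self-dual, anti-self-dual or locally abelian.

On homogeneous spaces the answer is positive. Bourguignon, Lawson and Simons [BLS], [BL] proved that a weakly stable Yang–Mills connection on the round $S^4$ with group $SU(2)$, $SU(3)$ or $U(2)$ is an instanton, and in [BL] weakly stable $SU(2)$-connections are shown to be split on every compact oriented homogeneous 4-manifold. Stern [St] proved that on these manifolds local minima are split for every compact group. (See [GX] for further work on the round sphere, and [HW] for nearly round metrics in dimensions above four.) These four-dimensional proofs construct variations from Killing or conformal vector fields, and leave open what happens for a general metric. Many solutions which are not instantons are known ([SSU], [SS], [Wa], [P]), but they come from min-max arguments or symmetry reduction, which do not give stability. When the group is not simply connected, minima can be obtained by fixing a class such as $w_2$ which survives bubbling ([Sed], [Y]). For a simply connected group there is no such class, and I know of no earlier example of a non-split local minimum for any metric on $S^4$.

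It is shown here that the converse fails on every closed oriented 4-manifold, for every compact simple simply connected group $G$, and on every $G$-bundle. Given an integer $N$, any metric can be altered inside a ball so that each bundle of charge between $-N$ and $N$ carries at least $N$ inequivalent non-split local minima (Theorem 4.1). For $G=SU(n)$ these have holonomy $SU(n)$ and are neither self-dual nor anti-self-dual. The conclusion holds throughout a $C^0$-open set of metrics, so it is not removed by a genericity assumption. Positive scalar curvature does not remove it either: there are such metrics on $S^4$ for which the trivial $SU(2)$-bundle has a non-flat local minimum (Theorem 5.1).

The minima are produced by a local model. It consists of a large tube $S^1\times(\text{cube})$ with many 2-handles attached, each of which penalises holonomy around the tube whose $p$-th power is non-trivial. To change that holonomy from an element of order $p$ to the identity, a connection must pass through arbitrarily high energy. Yet the surrounding metric can be chosen so that both states have almost no energy. Copies of the model are grafted into the manifold along long necks, and the necks exclude split connections. This in turn prevents minimising sequences from bubbling.

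Several ingredients have precedents. Shaping a domain so as to create local minima is familiar for scalar equations ([Ma], [KS]). Holonomy averaged over a tube appears in Floer's perturbations [F]. Deformation into a skeleton and degenerate pull-back metrics are used to make energies and volumes small in [Wh] and [Ba]. Connected sums of connections along long necks are studied in [D]. The exclusion of bubbling by a strict gluing inequality goes back to Brezis and Coron [BC] and Taubes [T]; see also [IM], [Y], [MR].

Section 1 sets up the variational scheme and §2 constructs the model. The estimates for long necks and small instantons occupy §3. The main theorem is proved in §4, and §5 treats positive scalar curvature.

## 1. Preliminaries.

This section fixes notation and gives a criterion for a set of connections to contain a critical point. Metrics and connections are smooth unless otherwise stated.

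Let $G$ be a compact, simple, simply connected Lie group with Lie algebra $\mathfrak g$. For a connection $A$ over an oriented Riemannian 4-manifold $(X,h)$ and $U\subset X$, put
$$E_h(A;U)=\int_U|F_A|^2,\qquad \kappa(A;U)=\int_U\big(|F_A^-|^2-|F_A^+|^2\big).$$
The metric or the set is omitted when it is clear. The number $\kappa$ does not depend on the metric, and $E_h\le N^4E_g$ whenever $N^{-1}g\le h\le Ng$.

Over a closed connected oriented 4-manifold $M$, a $G$-bundle is classified by an integer $k$, its *charge*, which is $c_2$ when $G=SU(n)$. The homomorphism $SU(2)\to G$ given by a long root preserves charge [AHS]. The invariant inner product on $\mathfrak g$ is normalised so that $\kappa(A;M)=8\pi^2k$. Thus
$$E(A)=2\|F_A^+\|^2+8\pi^2k=2\|F_A^-\|^2-8\pi^2k. \tag{1.1}$$

A connection $A$ is a *local minimum* if $E(A+a)\ge E(A)$ for all $a$ sufficiently small in the Sobolev space $L^2_1$. It is then a weakly stable Yang–Mills connection. It is *split* if, for every path from a point $y$ to a point $x$, the components of $F_A^+(x)$ commute with the parallel transports of the components of $F_A^-(y)$.

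Let $d$ denote the bi-invariant distance on $G$. If $\sigma\colon S^1\times[0,1]\to X$ is a homotopy between loops $\ell_0$ and $\ell_1$, the usual formula for the variation of holonomy gives
$$d\big({\rm hol}_A(\ell_0),{\rm hol}_A(\ell_1)\big)\le\int_{S^1\times[0,1]}|\sigma^*F_A|, \tag{1.2}$$
where the left side is the distance between conjugacy classes.

The following statement collects the compactness, regularity and removable singularity theorems of Uhlenbeck [U1], [U2], in the form used by Sedlacek [Sed].

**Proposition 1.3.** *Let $A_i$ be connections of bounded energy on $G$-bundles over $X$. After passing to a subsequence, there are a finite set $S$, a countable cover of $X\setminus S$ by balls, and on each ball smooth Coulomb gauges for all large $i$, in which the connection forms converge weakly in $L^2_1$, the curvatures weakly in $L^2$, and the transition functions weakly in $L^4_1$. If the limiting forms satisfy the Yang–Mills equation weakly, then they and the limiting transition functions are smooth, and the resulting connection extends to a Yang–Mills connection $A$ on a $G$-bundle over $X$.* ∎

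When the last conclusion holds, write $A_i\rightharpoonup A$.

Let $Q\subset\mathbb R^3$ be an open cube, let $\ell\colon S^1\times Q\to X$ be an open embedding, and let $\psi\colon G\to[0,1]$ be a smooth class function. With $\ell_v=\ell(\cdot,v)$, the gauge-invariant function
$$\Phi(A)=\frac1{|Q|}\int_Q\psi\big({\rm hol}_A(\ell_v)\big)\,dv$$
will be called a *Wilson average*.

**Lemma 1.4.** *Let $\Phi$ be a Wilson average on $X$.*

*(a) If $A_i\rightharpoonup A$ then $\Phi(A_i)\to\Phi(A)$.*

*(b) If $\Phi$ takes only the values $0$ and $1$ on flat connections over $X$, there is an $\epsilon>0$ such that $|\Phi(A)-\frac12|\ge\frac14$ whenever $E(A;X)<\epsilon$.*

**Proof:** (a) It is enough to prove convergence along a subsequence of any given subsequence. Only finitely many of the loops $\ell_v$ meet $S$. Every other parameter has a neighbourhood $Q'$ for which $S^1$ can be cut into finitely many arcs $I$, with each $\ell(I\times Q')$ relatively compact in one of the balls.

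By Rellich's theorem the connection forms converge in $L^2$ on these sets. By compactness of the trace map, the transition functions converge in $L^2$ on the hypersurfaces between them. So along a subsequence, for almost every $v\in Q'$, the connection forms converge in $L^1$ on each arc of $\ell_v$ and the transition functions converge at the ends of the arcs. For these $v$ the holonomies converge. A diagonal argument over countably many $Q'$ and dominated convergence give the result.

(b) Otherwise there are connections $A_i$ with $E(A_i;X)\to0$ and $|\Phi(A_i)-\frac12|<\frac14$. The limit in Proposition 1.3 has zero curvature, so a subsequence satisfies $A_i\rightharpoonup A$ with $A$ flat. This contradicts (a). ∎

Now let $\Phi_1,\dots,\Phi_m$ be Wilson averages on the closed manifold $M$. Suppose that for some $\Lambda>0$ the following holds for connections on all $G$-bundles over $M$:
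$$E(A)<\Lambda\quad\Longrightarrow\quad\Phi_j(A)\ne\tfrac12\ \text{ for every }j. \tag{1.5}$$
For $J\subset\{1,\dots,m\}$ let $\mathcal T_J$ be the set of connections with $E(A)<\Lambda$ and $\{j:\Phi_j(A)>\frac12\}=J$. Let $\mathcal T_J(k)$ consist of those of charge $k$.

**Proposition 1.6.** *Assume (1.5).*

*(a) A path of connections of energy less than $\Lambda$ which meets $\mathcal T_J$ is contained in it. A connection which minimises $E$ over $\mathcal T_J(k)$ is a local minimum.*

*(b) Suppose $\mathcal T_J(k)$ is non-empty, and let $e$ be the infimum of $E$ over it. Then $\mathcal T_J$ contains a Yang–Mills connection $A$, possibly of another charge, such that*
$$2\|F_A^+\|^2\le e-8\pi^2k,\qquad 2\|F_A^-\|^2\le e+8\pi^2k. \tag{1.7}$$

**Proof:** (a) The first assertion follows from (1.5) and the intermediate value theorem. If $A\in\mathcal T_J$ and $a$ is smooth and small in $L^2_1$, the segment from $A$ to $A+a$ has energy less than $\Lambda$, so $A+a\in\mathcal T_J$. The second assertion follows, since smooth forms are dense in $L^2_1$.

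(b) Apply Proposition 1.3 to a minimising sequence $A_i$. Let $\phi$ be a smooth $\mathfrak g$-valued 1-form with compact support in one of the balls. In the chosen gauges,
$$E(A_i+t\phi)=E(A_i)+2t\langle F_{A_i},d_{A_i}\phi\rangle+O(t^2)$$
uniformly in $i$. Since $d_{A_i}\phi$ converges strongly in $L^2$, the inner product tends to the corresponding inner product $c$ for the limiting form.

Suppose $c<0$. Then there is a $t_0>0$ such that $E(A_i+t\phi)\le E(A_i)+ct$ for $0\le t\le t_0$ and all large $i$. By (a), $A_i+t_0\phi$ lies in $\mathcal T_J(k)$, and its energy is eventually less than $e$, which is impossible. Replacing $\phi$ by $-\phi$ shows that $c=0$.

Hence $A_i\rightharpoonup A$ for a Yang–Mills connection $A$. The inequalities (1.7) follow from (1.1) and the weak lower semicontinuity of $\|F^+\|$ and $\|F^-\|$. In particular $E(A)\le e<\Lambda$, so Lemma 1.4(a) and (1.5) give $A\in\mathcal T_J$. ∎

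One more standard consequence of Uhlenbeck's work will be needed.

**Lemma 1.8.** *For each $\eta>0$ there is an $\epsilon>0$ with the following property. If $A$ is a connection over the closed 4-ball $D$ whose restriction to the round boundary $S^3$ has curvature less than $\epsilon$ in $L^2$, then $\kappa(A;D)$ is within $\eta$ of $8\pi^2\mathbb Z$.*

**Proof:** Consider a sequence whose boundary curvatures $F_i$ tend to zero in $L^2$. In dimension three there is no bubbling [U1], and every flat connection on $S^3$ is trivial. So along a subsequence there are gauges on $S^3$ in which the connection forms $a_i$ tend to zero weakly in $L^2_1$, and hence strongly in $L^3$. By approximation these gauges can be taken smooth. Modulo $8\pi^2\mathbb Z$, the number $\kappa(A_i;D)$ is a fixed multiple of the Chern–Simons integral
$$\int_{S^3}\big\langle a_i\wedge(F_i-\tfrac16[a_i\wedge a_i])\big\rangle,$$
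which tends to zero. ∎

## 2. A local model.

The aim of this section is to construct a metric and a Wilson average on $\mathbb R^4$ for which the value $\frac12$ requires large energy, while the value $1$ is attained with small energy.

The class function is chosen first. Fix a maximal torus $\mathbb T\subset G$ and a faithful representation of $G$, of dimension $n_0$ say. Consider the connected semisimple subgroups of $G$ of rank less than that of $G$, including the trivial subgroup. Each has a maximal torus conjugate to a proper subtorus of $\mathbb T$, and this subtorus is generated by the coroots of the subgroup. A coroot extends to a homomorphism from $SU(2)$, so its weights in the representation have absolute value less than $n_0$. Hence only finitely many subtori occur.

Let $\Sigma\subset G$ be the union of the conjugates of these subtori. It is compact, it contains all the subgroups just described, and it meets $\mathbb T$ in finitely many proper subtori. There is therefore an element $u\notin\Sigma$ of some finite order $p\ge2$. The solutions of $x^p=1$ in $G$ form finitely many conjugacy classes. Choose a smooth class function $\psi\colon G\to[0,1]$ which equals $1$ at $u$, and vanishes on $\Sigma$ and on all the other classes of solutions. (For $SU(2)$ one can take $u=-1$ and $p=2$.)

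Write $\mathbb R^4=\mathbb C^2$ with coordinates $(z,w)$, where $z=re^{i\theta}$. Fix a metric on the $z$-plane which equals $dr^2+d\theta^2$ for $r\ge1$, and let $g_1$ be its product with $|dw|^2$. For a positive integer $L$ set
$$Q=(1,L+1)\times(0,L)^2,\qquad \ell(\theta,r,w)=(re^{i\theta},w).$$
Let $\Phi$ be the Wilson average defined by $\ell$ and $\psi$, and let $\Theta$ be the closure of the image of $\ell$.

Divide $(0,L)^2$ into unit squares. For the centre $q$ of each square put
$$H_q=\{(z,w):\ |z|\le1,\ |z-\zeta^p|\le\tfrac12\},\qquad\text{where }\zeta=4(w-q).$$
On $H_q$ one has $|w-q|<\frac12$, so these sets are disjoint. For a fixed value of $s=z-\zeta^p$, the set $\{\zeta:|\zeta^p+s|\le1\}$ is a star-shaped disc. Thus $H_q$ is a copy of $D^2\times D^2$ meeting $\Theta$ in $\partial D^2\times D^2$. Its core $\zeta\mapsto(\zeta^p,q+\zeta/4)$ has boundary winding $p$ times around $\Theta$. It follows that
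$$K=\Theta\cup\bigcup_qH_q$$
has the homotopy type of a circle with $L^2$ discs attached by maps of degree $p$.

**Lemma 2.1.** *For every $\Lambda_1>0$ there is an $L$ such that every connection over a neighbourhood of $K$ with $E_{g_1}(A;K)\le\Lambda_1$ has $\Phi(A)\ne\frac12$.*

**Proof:** Constants in this proof are independent of $L$ and $A$. Let $Q_q\subset Q$ be the product of $(1,2)$ with the open unit square centred at $q$, and let $\Phi_q$ be the Wilson average over $Q_q$. Let $X_q$ be the interior of $H_q\cup\overline{\ell(S^1\times Q_q)}$. The $X_q$ are disjoint, and translations in $w$ identify them isometrically.

The core of $H_q$, extended slightly beyond $|\zeta|=1$, lies in $X_q$. So for $v\in Q_q$ the $p$-th power of $\ell_v$ is null-homotopic in $X_q$, and $\Phi_q$ takes only the values $0$ and $1$ on flat connections over $X_q$. By Lemma 1.4(b) there is an $\epsilon>0$ such that $|\Phi_q(A)-\frac12|\ge\frac14$ for all but at most $\Lambda_1/\epsilon$ values of $q$.

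Put $f(v)=\psi({\rm hol}_A(\ell_v))$. By (1.2), $|\nabla f(v)|\le C\int_{\ell_v}|F_A|\,d\theta$, and hence $\int_Q|\nabla f|^2\le C\Lambda_1$. Suppose that the mean of $f$ over $Q$ is $\frac12$. Integration in the $r$-direction and the Poincaré inequality on $Q$ give, for every $r$,
$$\int_{\{r\}\times(0,L)^2}|f-\tfrac12|^2\ \le\ \frac2L\int_Q|f-\tfrac12|^2+2L\int_Q|\nabla f|^2\ \le\ CL\Lambda_1. \tag{2.2}$$
Integrating over $1<r<2$,
$$\frac1{16}\Big(L^2-\frac{\Lambda_1}\epsilon\Big)\le\sum_q|\Phi_q(A)-\tfrac12|^2\le CL\Lambda_1 .$$
This is false for large $L$. ∎

The lemma involves the metric only on $K$. The freedom which remains elsewhere is used next.

**Lemma 2.3.** *For every $L$ and every $\delta>0$ there are a metric $g_*$ on $\mathbb R^4$, equal to $g_1$ near $K$, and a compactly supported connection form $a_*$ such that $\Phi(a_*)=1$ and $E_{g_*}(a_*)<\delta$.*

**Proof:** Let $Y=S^3/(\mathbb Z/p)$ be a lens space, with a metric $g_Y$ and a smooth triangulation. Every $G$-bundle over $Y$ is trivial, so there is a flat connection form $\alpha$ on $Y$ with holonomy $u$ around a generator of $\pi_1(Y)$.

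By the description of its homotopy type, $K$ maps to the 2-skeleton of $Y$ in such a way that the loops $\ell_v$ go to this generator. Extend the map to a compact polyhedral neighbourhood $\Omega$ of $K$ and replace it by a simplicial approximation $f_0$. On the interior of $\Omega$ the map $f_0$ is locally Lipschitz, and $df_0$ has rank at most $2$ almost everywhere.

Choose a smooth function $\chi\colon\mathbb R^4\to[0,1]$, supported in the interior of $\Omega$ and equal to $1$ near $K$. Embed $Y$ in a Euclidean space, mollify $f_0$, and project back to $Y$. This gives smooth maps $f_i$ near ${\rm supp}\,\chi$ which converge uniformly to $f_0$, and whose derivatives are bounded and converge almost everywhere to $df_0$. The maps $\Psi_i=(f_i,\chi)$ into $Y\times\mathbb R$ therefore satisfy
$$\int_{{\rm supp}\,\chi}|\det d\Psi_i|\longrightarrow0 .$$

Let $s$ be the coordinate on $\mathbb R$ and set $a_*=\chi f_i^*\alpha=\Psi_i^*(s\alpha)$. For large $i$ its holonomy around each $\ell_v$ is conjugate to $u$, so $\Phi(a_*)=1$. Its curvature is supported in the compact set $W=\overline{\{0<\chi<1\}}$, which is disjoint from $K$. Take any metric $g_*$ which equals $g_1$ near $K$ and equals
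$$\Psi_i^*(g_Y+ds^2)+t^2g_1$$
near $W$, where $t>0$.

Near $W$ the differential of $\Psi_i$ does not increase lengths. So $|F_{a_*}|_{g_*}$ is bounded by the supremum of the curvature of $s\alpha$ on $Y\times[0,1]$, which is independent of $i$ and $t$. As $t\to0$ the $g_*$-volume of $W$ tends to $\int_W|\det d\Psi_i|$. It remains to take $i$ large and then $t$ small. ∎

Choose a Euclidean ball $D_0=\{|x|<R\}$ containing ${\rm supp}\,a_*$ and $\{|z|\le L+1\}\times[0,L]^2$. The metric $g_*$ can be taken to be $|x|^{-2}|dx|^2$ outside $D_0$. Then
$$D_T=\{|x|<Re^T\}$$
consists of $D_0$ and a round cylindrical neck $S^3\times[0,T)$.

Each loop $\ell_{(r,w)}$ bounds the disc $\{|z|\le r\}\times\{w\}$ in $D_0$. Applying (1.2) to these discs and averaging gives, for every connection $A$ over $D_0$,
$$\frac1{|Q|}\int_Qd\big({\rm hol}_A(\ell_v),1\big)\,dv\le C_*\,E_{g_*}(A;D_0)^{1/2}. \tag{2.4}$$
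The constant $C_*$ depends on $L$ and $g_*$, but not on $T$.

## 3. Long necks and small instantons.

Two further facts are needed. The first restricts the Yang–Mills connections which can occupy the model once its neck is long.

**Proposition 3.1.** *Fix $L$, $g_*$ and $N\ge1$. For all sufficiently large integers $T$ the following holds. Let $h$ be a metric on $D_T$ with $N^{-1}g_*\le h\le Ng_*$, and let $A$ be an $h$-Yang–Mills connection over $D_T$ with*
$$E_h(A;D_T)<4\pi^2,\qquad\Phi(A)>\tfrac12 .$$
*Then the holonomy algebra of $A$ is semisimple of the same rank as $G$, and $A$ is not split.*

**Proof:** Write $o(1)$ for quantities which tend to zero as $T\to\infty$, uniformly in $h$ and $A$. Let $\mathfrak h=\mathfrak z\oplus\mathfrak s$ be the holonomy algebra, with $\mathfrak z$ its centre and $\mathfrak s$ semisimple. Since $D_T$ is contractible, the holonomy bundle has a section. In this gauge $A=a_0+a'$, where $a_0$ has values in $\mathfrak z$ and $a'$ has values in $\mathfrak s$. The curvature is the orthogonal sum of $\omega=da_0$ and $F_{a'}$, and the Yang–Mills equation gives $d^*\omega=0$.

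Some segment $Z=S^3\times[t,t+1]$ of the neck has $\int_Z|\omega|^2=O(1/T)$. As $H^2(Z;\mathbb R)=0$, Hodge theory gives a 1-form $b$ on $Z$ with $db=\omega$ and $\|b\|_{L^2(Z)}\le C\|\omega\|_{L^2(Z)}$. As $H^1(Z;\mathbb R)=0$, the form $a_0-b$ is exact on $Z$, so $b$ extends to a primitive of $\omega$ on $D_{t+1}$.

Let $\chi\ge0$ be a cut-off function, equal to $1$ on $D_t$ and supported in $D_{t+1}$, with derivative bounded independently of $T$. Pairing $d^*\omega=0$ with $\chi b$ gives
$$E_h(a_0;D_0)\le\int\chi|\omega|^2=-\int_Z\langle\omega,d\chi\wedge b\rangle=o(1). \tag{3.2}$$

Since $a_0$ and $a'$ commute, the holonomy of $A$ is the product of their holonomies. Suppose $\mathfrak s$ has rank less than that of $G$. Then the holonomies of $a'$ lie in $\Sigma$, where $\psi$ vanishes. As $\psi$ is Lipschitz, (3.2) and the estimate (2.4) for $a_0$ give $\Phi(A)=o(1)$, contrary to hypothesis. So for large $T$ the algebra $\mathfrak s$ has full rank, and $\mathfrak z=0$.

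Suppose now that $A$ is split. The parallel transports of the components of $F_A^\pm$ to the base point span ideals $\mathfrak k^\pm$ of $\mathfrak h$, and $[\mathfrak k^+,\mathfrak k^-]=0$. Hence at least one of the two projects to zero in each simple factor of $\mathfrak h$. Grouping the factors gives $A=a_++a_-$, where $a_+$ is self-dual, $a_-$ is anti-self-dual, and the two have values in commuting orthogonal ideals.

On some slice $S^3\times\{t\}$ of the neck, $\int|F_A|^2=O(1/T)$. By Lemma 1.8 the numbers
$$E_h(a_\pm;D_t)=|\kappa(a_\pm;D_t)|$$
are within $o(1)$ of $8\pi^2\mathbb Z$. They are less than $4\pi^2$, so they are $o(1)$. Thus $E_h(A;D_0)=o(1)$. Since $\psi(1)=0$, (2.4) again gives the contradiction $\Phi(A)=o(1)$. ∎

The second fact is Taubes' observation [T] that a small anti-self-dual instanton, suitably oriented, lowers the self-dual energy of a background connection. A proof is included to cover general $G$ and general metrics.

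**Lemma 3.3.** *Let $A$ be a connection of charge $k$ over $M$ which is Yang–Mills on a neighbourhood $U$ of a point $x_0$, and let $\eta>0$. There is a connection $A'$ of charge $k+1$, isomorphic to $A$ outside a compact subset of $U$, with*
$$\|F^+_{A'}\|^2<\|F_A^+\|^2+\eta .$$
*If $F_A^+(x_0)\ne0$, it can be chosen with $\|F^+_{A'}\|^2<\|F_A^+\|^2$. The same statements hold with $F^-$ and $k-1$ in place of $F^+$ and $k+1$.*

**Proof:** Take oriented normal coordinates $x\in\mathbb H$ centred at $x_0$ and put $\rho=|x|$. In radial gauge $A$ is a form $a$ with $|a|\le C\rho$. Identify $\mathfrak{su}(2)$ with ${\rm Im}\,\mathbb H$ and set $\beta={\rm Im}(x\,d\bar x)/\rho^2$. Then $d\beta=-\beta\wedge\beta$, so
$$dx\wedge d\bar x=2\rho\,d\rho\wedge\beta-\rho^2\beta\wedge\beta .$$
The left side is self-dual for the Euclidean metric. The Euclidean Hodge star therefore interchanges the two terms on the right, and the self-dual part of $\beta\wedge\beta$ is $-dx\wedge d\bar x/2\rho^2$. The form
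$$b=\frac{\lambda^2}{\rho^2+\lambda^2}\,\beta$$
is the standard anti-self-dual instanton of charge $1$ and scale $\lambda$, in singular gauge.

Let $\iota\colon\mathfrak{su}(2)\to\mathfrak g$ be a conjugate of the long root embedding. Put $c=\chi\,\iota(b)$, where $\chi$ is a fixed cut-off function supported in a coordinate ball in $U$ and equal to $1$ near $x_0$. Away from $x_0$,
$$F^+_{a+c}-F_A^+=(d_Ac+c\wedge c)^+=F_c^++[a\wedge c]^+ .$$
The metric is Euclidean up to $O(\rho^2)$, and $|F_b|\le C\lambda^2/(\rho^2+\lambda^2)^2$. So the right side is bounded by $C\lambda^2/(\rho^2+\lambda^2)$, and its squared $L^2$ norm is $O(\lambda^4|\log\lambda|)$.

On $U$ one has $d_A^*F_A^+=0$. Since $|c|\le C/\rho$, integration by parts produces no boundary term at $x_0$, and $\int\langle F_A^+,d_Ac\rangle=0$. In the term $\int\langle F_A^+,c\wedge c\rangle$, replacing $F_A^+$, $\chi$ and the metric by their values at $x_0$ introduces an error $O(\lambda^3)$. Using $\int_{\mathbb R^4}\lambda^4\rho^{-2}(\rho^2+\lambda^2)^{-2}=\pi^2\lambda^2$, it follows that
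$$\|F^+_{a+c}\|^2=\|F_A^+\|^2-\pi^2\lambda^2\big\langle F_A^+(x_0),\iota(dx\wedge d\bar x)\big\rangle+O(\lambda^3). \tag{3.4}$$

As $\iota$ is conjugated by elements of $G$, the inner product in (3.4) defines a linear combination of matrix coefficients of the adjoint representation, and so has mean zero on $G$. That representation is absolutely irreducible, and the three components of $\iota(dx\wedge d\bar x)$ are linearly independent. Hence the function is not identically zero if $F_A^+(x_0)\ne0$. In that case choose $\iota$ to make it positive. The required inequalities then hold for $a+c$ when $\lambda$ is small.

Finally, cut $a$ off between the radii $\tau$ and $2\tau$ so that it vanishes near $x_0$. This alters the curvature of $a+c$ by a bounded amount on a ball of radius $2\tau$, so the inequalities persist for small $\tau$. The new connection $A'$ equals $\iota(b)$ near $x_0$, and so extends smoothly across $x_0$ on a new bundle. As $\lambda,\tau\to0$, the difference $F_{A'}-F_A-\iota(F_b)$ tends to zero in $L^2$ on the coordinate ball, while $F_b$ concentrates at $x_0$. So the charge of $A'$ is $k+1$.

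Reversing the orientation gives the last statement. ∎

As $U$ shrinks to $x_0$, the proportion of the loops of a Wilson average which meet $U$ tends to zero. The connection $A'$ can therefore be chosen so that any finite number of Wilson averages change by as little as desired.

## 4. Existence of local minima.

The preceding results can now be assembled.

**Theorem 4.1.** *Let $G$ be a compact, simple, simply connected Lie group. Let $(M,g_0)$ be a closed, connected, oriented Riemannian 4-manifold, $B\subset M$ an open ball, and $N$ a positive integer. There is a metric $g$ on $M$, equal to $g_0$ outside $B$, with the following property. For every metric $h$ with $N^{-1}g\le h\le Ng$, every $G$-bundle over $M$ of charge $k$ with $|k|\le N$ carries at least $N$ gauge-inequivalent smooth connections $A$ such that:*

1. *$A$ is a local minimum of $E_h$, and every path from $A$ to a connection of smaller energy contains a connection of energy at least $8\pi^2(N+1)$;*
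2. *$8\pi^2|k|<E_h(A)<8\pi^2|k|+1/N$;*
3. *$A$ is not split, and in particular is neither self-dual nor anti-self-dual;*
4. *the holonomy algebra of $A$ is semisimple of the same rank as $G$, and if $G=SU(n)$ the holonomy group is $SU(n)$.*

**Proof:** Put $\Lambda=8\pi^2(N+1)$ and $m=3N+2$. First choose $L$ by Lemma 2.1 with $\Lambda_1=N^4\Lambda$. Next choose $g_*$ and $a_*$ by Lemma 2.3 with $\delta=1/(2mN^5)$. Then choose $T$ by Proposition 3.1. Embed $m$ disjoint copies of $\overline{D_T}$ in $B$, and let $g$ be any metric which equals $g_*$ on each copy and $g_0$ outside $B$. Let $\Phi_j$ be the Wilson average in the $j$-th copy.

Fix $h$ and $k$ as in the statement. From now on energies are taken with respect to $h$. By Lemma 2.1, condition (1.5) holds. Let $J\subset\{1,\dots,m\}$ have at least $2N+2$ elements.

*Every Yang–Mills connection $A\in\mathcal T_J$ has properties 3 and 4.* Since $E(A)<\Lambda$, there is a $j\in J$ such that $A$ has energy less than $\Lambda/(2N+2)=4\pi^2$ on the $j$-th copy. By Proposition 3.1 its restriction to that copy is not split, so neither is $A$. Its holonomy algebra contains a semisimple subalgebra of full rank, and so is itself semisimple of full rank. In $\mathfrak{su}(n)$ the only such subalgebra is $\mathfrak{su}(n)$, because the root system $A_{n-1}$ has no proper subsystem of rank $n-1$.

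*The set $\mathcal T_J(k)$ is non-empty.* On the trivial bundle take the connection form which equals $a_*$ on the copies indexed by $J$ and vanishes elsewhere. It has $\Phi_j=1$ for $j\in J$ and $\Phi_j=0$ otherwise, and its energy is less than $mN^4\delta=1/(2N)$. Apply Lemma 3.3 in $|k|$ disjoint balls outside all the copies. By (1.1) this gives an element of $\mathcal T_J(k)$ of energy less than $8\pi^2|k|+1/N$. So the infimum $e$ of the energy over $\mathcal T_J(k)$ satisfies
$$e<8\pi^2|k|+1/N. \tag{4.2}$$

*The infimum is attained.* Let $A\in\mathcal T_J$ be the Yang–Mills connection given by Proposition 1.6(b), and let $k'$ be its charge. It is not split, so neither $F_A^+$ nor $F_A^-$ vanishes identically.

Suppose $k'<k$. Apply the strict form of Lemma 3.3 in $k-k'$ disjoint balls centred at points where $F_A^+\ne0$. Take the balls so small that no $\Phi_j$ crosses $\frac12$. The result is a connection $A'$ of charge $k$ which, by (1.1) and (1.7), satisfies
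$$E(A')=2\|F^+_{A'}\|^2+8\pi^2k<2\|F_A^+\|^2+8\pi^2k\le e .$$
Then $A'\in\mathcal T_J(k)$, contradicting the definition of $e$. The case $k'>k$ is excluded in the same way, using $F^-$. Hence $k'=k$, and (1.7) gives $E(A)=e$.

Property 1 now follows from Proposition 1.6(a). Property 2 follows from (4.2), (1.1) and property 3. There are at least $N$ choices of $J$, and they give inequivalent connections because the $\Phi_j$ are gauge-invariant. ∎

**Remarks:** **1.** For $N\ge2$ the admissible metrics $h$ contain a $C^0$-neighbourhood of $g$. By conformal invariance, the conclusion also holds for every metric conformal to one of them.

**2.** No existence theorem for instantons on $M$ is used. The theorem applies equally to bundles which carry none.

**3.** The metric $g$ depends on $N$. Nothing is claimed about all bundles for a single metric, about Einstein metrics, or about metrics close to a homogeneous one.

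## 5. Positive scalar curvature.

The construction of §2 gives no control of the curvature of the metric. On the trivial bundle a small energy barrier is enough, and such a barrier can be created by surgeries which preserve positive scalar curvature.

Let $\pi$ be the group of the figure-eight knot, with its presentation on two meridians
$$\pi=\langle\mu,\nu\mid\omega\mu\omega^{-1}\nu^{-1}\rangle,\qquad\omega=\mu^{-1}\nu\mu\nu^{-1}.$$
The conjugacy classes of irreducible representations $\pi\to SU(2)$ form a circle ([Bu], [Kl]). In particular they form a non-empty compact set, on which the image of the commutator $[\mu,\nu]$ stays away from $1$. Reducible representations send this commutator to $1$. So there is a smooth class function $\psi\colon SU(2)\to[0,1]$ with $\psi(1)=0$ which equals $1$ at the image of $[\mu,\nu]$ under every irreducible representation.

**Theorem 5.1.** *For every $\delta>0$ there is a metric of positive scalar curvature on $S^4$ for which the trivial $SU(2)$-bundle carries a local minimum $A$ with holonomy $SU(2)$ and $0<E(A)<\delta$. This connection is neither self-dual nor anti-self-dual.*

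**Proof:** Form an orientable 5-dimensional handlebody with two 1-handles and one 2-handle according to the presentation of $\pi$, and let $X$ be its boundary. Then $\pi_1(X)=\pi$. Since $X$ is obtained from $S^4$ by surgeries of codimension at least three, it has a metric $g_X$ of positive scalar curvature [GL].

Let $\gamma\subset X$ be an embedded loop representing $\mu$, and attach a further 2-handle along it. Homotopic loops in a 4-manifold are isotopic, so this handle cancels the 1-handle $\mu$. The relator then becomes $\nu^{-1}$, and the remaining two handles cancel as well; (cf. [AC]). Thus surgery on $\gamma$ turns $X$ into $S^4$.

Let $X_0$ be the complement of a closed tubular neighbourhood of $\gamma$, so that $\pi_1(X_0)=\pi$. Define a Wilson average $\Phi$ using $\psi$ and a tube around a loop in $X_0$ representing $[\mu,\nu]$. It takes only the values $0$ and $1$ on flat connections over $X_0$. Let $\epsilon$ be given by Lemma 1.4(b) for $(X_0,g_X)$, and put $\Lambda=\min(\epsilon,\delta,8\pi^2)$. Then (1.5) holds for every metric on $S^4$ which equals $g_X$ on $X_0$.

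The construction of Gromov and Lawson ([GL], proof of Theorem A) gives a metric of positive scalar curvature on $X\setminus\gamma$ which equals $g_X$ on $X_0$ and whose end is a standard product $S^1\times[0,\infty)\times S^2(\tau_0)$. On this end the metric
$$d\theta^2+dt^2+\tau(t)^2g_{S^2}$$
has scalar curvature $2\tau^{-2}(1-\dot\tau^2-2\tau\ddot\tau)$. By varying $\tau$ slowly, the radius can be reduced from $\tau_0$ to any $\tau_1>0$ while the scalar curvature stays positive. Close the end with $D\times S^2(\tau_1)$, where $D$ is a fixed disc of non-negative curvature which is a product near its boundary. This gives a metric of positive scalar curvature on $S^4$.

Take an irreducible flat connection on $X\setminus\gamma$. On the end it has the form $\xi\,d\theta$ for a constant $\xi\in\mathfrak{su}(2)$. Extend it over $D\times S^2(\tau_1)$ as $\xi\alpha$, where $\alpha$ is a fixed 1-form on $D$ equal to $d\theta$ near the boundary. The resulting connection has $\Phi=1$ and energy
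$$4\pi\tau_1^2\,|\xi|^2\int_D|d\alpha|^2,$$
which is less than $\Lambda$ for small $\tau_1$.

The set $\mathcal T=\{E<\Lambda,\ \Phi>\frac12\}$ is therefore non-empty. Since $\Lambda\le8\pi^2$, all its members have charge zero. By Proposition 1.6 the energy attains its infimum on $\mathcal T$ at a local minimum $A$.

A flat connection on $S^4$ has $\Phi=0$, so $A$ is not flat. By (1.1) it is then neither self-dual nor anti-self-dual. Its holonomy group is connected. If that group were a circle, the curvature would be a non-zero harmonic 2-form on $S^4$, which is impossible. Hence the holonomy group is $SU(2)$. ∎
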